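\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),itemsep=0pt,topsep=3pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{supp}

\title{Fixed points and free subgroups for actions on proper two-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group acting on a proper CAT(0) space of dimension two has a global fixed point as soon as each of its elements has a fixed point.
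This applies to all finitely generated torsion groups.
We deduce it from a Tits alternative: any group acting on such a space fixes a point at infinity, preserves a flat, or contains a free subgroup of rank two with quasi-isometrically embedded orbits.
The space need not be polyhedral or geodesically complete, and the action need not be discrete or cocompact.
\end{abstract}

\tableofcontents

\section{Introduction}
The purpose of this paper is to show that finitely generated torsion groups cannot act without a global fixed point on proper CAT(0) spaces of dimension two.

A finitely generated torsion group has a fixed point whenever it acts on a tree~\cite{Ser80} or, by Schur's theorem, on a Euclidean space.
Whether this remains true on other CAT(0) spaces which are proper, or of finite dimension, is an old question; see~\cite{HO21,IK24} for its history.
It contains the question of Swenson~\cite{Swe99} on torsion subgroups of CAT(0) groups, and for finite-dimensional complexes a positive answer is conjectured in~\cite[Conjecture~1.5]{NOP22}.

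Norin, Osajda and Przytycki~\cite{NOP22} answered the question for two-dimensional CAT(0) \emph{complexes}.
For locally finite ones, they only need that each element fixes a point.
Osajda and Przytycki~\cite{OP22} then proved the Tits alternative for actions on two-dimensional complexes with a bound on the order of cell stabilizers.
These works use the triangulation to produce closed geodesics, following Ballmann and Brin~\cite{BB95}.

Without a cell structure, the known results restrict the group or the action.
Fixed points on finite-dimensional CAT(0) spaces were found by Izeki and Karlsson~\cite{IK24} for torsion groups of subexponential growth.
Hou, Izeki, Ji, Karlsson and Wu~\cite{HIJKW26} found them for amenable torsion groups and for groups of bounded exponent, and thereby settled Swenson's question.
Schillewaert~\cite{Sch26} treated actions by elliptic isometries with a uniform elliptic gap.
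We also refer to~\cite{JW25} for visibility spaces.
To our knowledge, the case of an arbitrary finitely generated torsion group has remained open for proper spaces of dimension two.
The difficulty is that an element of large order can be a rotation by a small angle about a distant point, and so can look like a translation at any prescribed scale.

\subsection*{Results}
All actions are by isometries, and they need not be faithful.
A metric space is \emph{proper} if its closed balls are compact.
The dimension of a proper CAT(0) space $X$ is its covering dimension, and $\bd X$ is its boundary at infinity.
A \emph{flat} is a subset isometric to $\R^k$ for some $k\geq0$; in particular, a point is a flat.

\begin{thm}[Local-to-global fixed point property]\label{thm:fixed}
Let a finitely generated group $\Gamma$ act on a proper CAT(0) space $X$ of dimension at most two.
If every element of $\Gamma$ fixes a point of $X$, then $\Gamma$ fixes a point of $X$.

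In particular, every action of a finitely generated torsion group on $X$ has a global fixed point.
\end{thm}

Theorem~\ref{thm:fixed} rests on an alternative which holds for all groups.

\begin{dfn}[Schottky subgroup]
Let $\Gamma$ act on $X$.
A \emph{Schottky subgroup} is a free subgroup $H\leq\Gamma$ of rank two whose orbit maps $H\to X$ are quasi-isometric embeddings.
\end{dfn}

\begin{thm}[Tits alternative]\label{thm:tits}
Let a group $\Gamma$ act on a proper CAT(0) space $X$ of dimension at most two.
Then at least one of the following holds:
\begin{enumerate}
\item $\Gamma$ fixes a point of $\bd X$;
\item $\Gamma$ preserves a flat in $X$;
\item $\Gamma$ contains a Schottky subgroup.
\end{enumerate}
\end{thm}

Adams and Ballmann~\cite{AB98} proved that amenable groups satisfy (i) or (ii) on any proper CAT(0) space.
Thus, in dimension two, their conclusion extends to all groups without non-abelian free subgroups.
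This gives a fixed point theorem which also covers groups such as torsion-free Tarski monsters.

\begin{cor}[Groups without free subgroups]\label{cor:nofree}
Let a finitely generated group $\Gamma$ act without a global fixed point on a proper CAT(0) space of dimension at most two.
Then $\Gamma$ contains a non-abelian free subgroup, or a subgroup of finite index which maps onto $\Z$.
\end{cor}

Both properness and the bound on the dimension are used in the proofs.
We make no claim about non-proper spaces or about higher dimensions.

\subsection*{Plan of proofs}
Suppose that $\Gamma$ is finitely generated and that all three conclusions of Theorem~\ref{thm:tits} fail.
By theorems of Izeki and of Karlsson and Margulis, a random walk on $\Gamma$ converges to $\bd X$.
Let $Y\subset\bd X$ be the support of its limit.
The proof has two main steps:
\begin{enumerate}
\item (Proposition~\ref{prop:paths}) any two points of $Y$ are joined \emph{inside $Y$} by a path of angular length at most $\pi$;
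\item (Proposition~\ref{prop:building}) a closed subset of $\bd X$ with this property is an $\R$-tree or the boundary of a Euclidean building in $X$.
\end{enumerate}

For (i), we try to play ping-pong with angular balls of radius $\theta$ about four random points of $Y$.
The slope of a Busemann function is monotone along geodesics, so in the limit a long word does not enlarge the radius.
Ping-pong succeeds if there is any room to spare.
Its failure for every $\theta$ produces points of $Y$ at every position between two given points, and these fill up a path because $\bd X$ is one-dimensional.

For (ii), we cut a loop in $Y$ into thin triangles of perimeter close to $2\pi$.
If the loop is essential as seen from a point $x\in X$, then so is one of the triangles.
A limit of such triangles bounds a flat through $x$.
A theorem of Kleiner then shows that the union of these flats is a building.

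If $Y$ is a tree, its center is a fixed point at infinity.
If $Y$ bounds a building, the random walk forces all points of $Y$ to be equally far from the singular directions.
This is possible only if the building is a flat.

Theorem~\ref{thm:fixed} is thereby reduced to groups which fix a point at infinity.
For these we pass to a rescaled limit and obtain an action on an $\R$-tree.

\section{Preliminaries}
This section collects the facts on CAT(0) and CAT(1) spaces that we use.
Our general reference is~\cite{BH99}.
Let $X$ be a proper CAT(0) space with a base point $o$.
We fix a non-principal ultrafilter $\omega$ on $\mathbb N$.

\subsection{Angles and Busemann functions}
The space $\overline X=X\cup\bd X$ is compact and metrizable in the cone topology.
We write $\Sigma_x$ for the completed space of directions at $x$, $\angle_x$ for its metric, and $\log_x\colon\overline X\setminus\{x\}\to\Sigma_x$ for the natural map.
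The angular metric on $\bd X$ is $\angle=\sup_x\angle_x$.

\emph{Convergence and open, closed and compact subsets of $\bd X$ refer to the cone topology.
Paths, loops, homotopies, lengths and Lipschitz constants refer to $\angle$.}

The following facts can be found in~\cite[II.9.2--II.9.13]{BH99}.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $(\bd X,\angle)$ is a complete CAT(1) space, its topology is finer than the cone topology, and $\angle$ is lower semicontinuous in the cone topology.
\item\label{A2} The map $\log_x$ is continuous, and it is $1$-Lipschitz on $(\bd X,\angle)$.
\item\label{A3} Let $c,c'$ be the rays from $x$ to $\xi,\eta\in\bd X$.
The comparison angle at $x$ between $c(r)$ and $c'(r')$ lies between $\angle_x(\xi,\eta)$ and $\angle(\xi,\eta)$, and tends to $\angle(\xi,\eta)$ as $r,r'\to\infty$.
Also $\angle_{c(r)}(\xi,\eta)\to\angle(\xi,\eta)$.
\item\label{A4} $\angle_x(y,\xi)+\angle_y(x,\xi)\leq\pi$ for distinct $x,y\in X$ and $\xi\in\bd X$.
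\end{enumerate}
We often use \ref{A1} as follows.
If $Y\subset\bd X$ is closed and $\sigma_k$ are $L_k$-Lipschitz maps from a fixed interval or circle to $Y$, with $L_k\to1$, then their pointwise $\omega$-limit is a $1$-Lipschitz map to $Y$.

Let $c_\xi$ be the ray from $o$ to $\xi$, and let $\beta_\xi(x)=\lim_{t\to\infty}(d(x,c_\xi(t))-t)$.
This function is convex and $1$-Lipschitz, vanishes at $o$, and depends continuously on $\xi$.
For an isometry $g$ we have
\begin{equation}\label{eq:cocycle}
\beta_{g\xi}(x)=\beta_\xi(g^{-1}x)-\beta_\xi(g^{-1}o).
\end{equation}
The derivative of $\beta_\xi$ along a geodesic leaving $x$ in a direction $v$ is $-\cos\angle_x(v,\xi)$.
With \ref{A3}, this gives
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}\frac{\beta_\xi(c_\eta(t))}{t}=-\cos\angle(\xi,\eta).
\end{equation}

Part (i) of the next lemma is the $\pi$-convergence of Papasoglu and Swenson~\cite{PS09}.
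We include a proof.

\begin{lem}[$\pi$-convergence]\label{lem:pi}
Let $g_n$ be isometries with $g_no\to a\in\bd X$ and $g_n^{-1}o\to b\in\bd X$, and let $z_n\to z$ in $\bd X$.
\begin{enumerate}
\item Every accumulation point $z'$ of $g_nz_n$ satisfies $\angle(z',a)\leq\pi-\angle(z,b)$.
\item If $\angle(z,b)>\pi/2$, then $\beta_{z_n}(g_n^{-1}o)\to+\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_n\colon[0,L_n]\to X$ be the geodesic from $o$ to $g_n^{-1}o$, and put $f_n=\beta_{z_n}\circ c_n$.
Fix $R>0$.
Since $f_n$ is convex and $f_n(0)=0$, for large $n$ we have
\[
f_n(R)+\bigl(f_n(L_n-R)-f_n(L_n)\bigr)\leq0.
\]
By~\eqref{eq:cocycle}, the term in parentheses is the value of $\beta_{g_nz_n}$ at the point of $[o,g_no]$ at distance $R$ from $o$.
Hence $\beta_z(c_b(R))+\beta_{z'}(c_a(R))\leq0$.
Dividing by $R$ and using~\eqref{eq:slope}, we get $\cos\angle(z,b)+\cos\angle(z',a)\geq0$, which is (i).

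For (ii), choose $R$ with $\beta_z(c_b(R))>0$ by~\eqref{eq:slope}.
Then $f_n(L_n)\geq(L_n/R)f_n(R)\to+\infty$.
\end{proof}

\subsection{Dimension and one-dimensional CAT(1) spaces}
For CAT$(\kappa)$ spaces which need not be proper we use Kleiner's geometric dimension.
It equals the supremum of the covering dimensions of compact subsets~\cite[Theorem~A]{Kle99}, and it drops by at least one on passing to a space of directions.
An ultralimit of CAT(0) spaces of dimension at most $n$ has dimension at most $n$; see~\cite[Lemma~11.1]{Lyt05} or~\cite[Proposition~6]{IK24}.

By \ref{A3}, the Euclidean cone over $(\bd X,\angle)$ embeds isometrically in the ultralimit of $(X,d/k,o)$.
Consequently, \emph{if $\dim X\leq2$, then $(\bd X,\angle)$ and all $\Sigma_x$ have dimension at most one}.

We call a loop \emph{essential} if it is not null-homotopic.

\begin{lem}\label{lem:cat1}
Let $\Sigma$ be a complete CAT(1) space of diameter at most $\pi$ and dimension at most one.
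\begin{enumerate}
\item For every $v\in\Sigma$, each essential loop contains a point at distance $\pi$ from $v$.
\item Every embedded circle in $\Sigma$ is essential and has finite length.
\item If $d(v,w)<\pi$, then each path from $v$ to $w$ of length less than $2\pi-d(v,w)$ contains $[v,w]$.
Each geodesic triangle of perimeter less than $2\pi$ is a tripod.
\item If three points divide a null-homotopic loop into three paths of length less than $\pi$, then they lie in an open ball of radius $\pi/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Open balls of radius $\pi$ are contractible, which gives (i).

A compact metric space of dimension at most one retracts onto every circle embedded in it.
Applied to the image of a null-homotopy, this shows that embedded circles are essential.
Hence open balls of radius $\pi$ contain no embedded circle.
In particular, convex balls of radius less than $\pi/2$ are $\R$-trees, so embedded circles are locally geodesic and have finite length.
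This proves (ii).

A loop of length less than $2\pi$ lies in an open ball of radius $\pi$.
Its image is therefore uniquely arcwise connected, and (iii) follows.

The universal cover of a path component of $\Sigma$, with its length metric, is an $\R$-tree by the Cartan--Hadamard theorem.
The loop in (iv) lifts to a loop in this tree.
The three lifted points have pairwise distances less than $\pi$, so they lie in an open ball of radius $\pi/2$.
The covering map is $1$-Lipschitz, and (iv) follows.
\end{proof}

\subsection{Euclidean buildings}
Euclidean buildings are understood in the sense of~\cite{KL97}; they include $\R^2$ and products of two geodesically complete trees.
We need the following theorem of Kleiner, whose proof is published in~\cite{BL06}.

\begin{thm}[\cite{BL06}]\label{thm:kleiner}
Let $Z$ be a proper CAT(0) space of dimension $n$.
If any two points of $Z$ lie in a common $n$-dimensional flat, then $Z$ is a Euclidean building.
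\end{thm}

Following~\cite{CE80}, we say that $a,b\in\bd X$ are \emph{dual} for a group $\Gamma$ acting on $X$ if there are $g_n\in\Gamma$ with $g_no\to a$ and $g_n^{-1}o\to b$.
This does not depend on $o$.

\begin{lem}\label{lem:type}
Let $\Gamma$ act on a proper two-dimensional Euclidean building $Z$.
If any two points of $\bd Z$ are dual, then $Z$ is isometric to $\R^2$.
\end{lem}

\begin{proof}
Give $Z$ the building structure for which $\bd Z$ is thick~\cite[Section~4.9]{KL97}, and suppose that $Z$ is not a flat.
The set $V$ of singular points of $\bd Z$ is then non-empty.
It is the set of branch points of $(\bd Z,\angle)$, so it is invariant under all isometries of $Z$.
The function $\tau(\xi)=\angle(\xi,V)$ is non-constant and depends only on the type of $\xi$.

All rays from $x$ through a point $y\neq x$ have the same type, so they define a number $\tau(x,y)$.
It is invariant under isometries.
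We have $\tau(x,y)=\tau(y,x)$, since $x$ and $y$ lie in an apartment, and the antipodal map of its boundary preserves the singular points.
Moreover $\tau(o,y_n)\to\tau(\xi)$ if $y_n\to\xi$, since the type of a segment from $o$ is $1$-Lipschitz with respect to comparison angles at $o$~\cite[Section~4.1]{KL97}.

For dual points $a,b$ we obtain
\[
\tau(a)=\lim_n\tau(o,g_no)=\lim_n\tau(g_n^{-1}o,o)=\tau(b).
\]
Thus $\tau$ is constant, a contradiction.
\end{proof}

\section{Paths in the limit set of a random walk}\label{sec:paths}
The aim of this section is to turn the absence of Schottky subgroups into the existence of short paths at infinity.
Throughout, $X$ is a proper CAT(0) space and $\Gamma$ is a finitely generated group acting on $X$ which \emph{fixes no point of $\bd X$ and preserves no flat}.
The dimension of $X$ enters only in Proposition~\ref{prop:paths}.

Let $\mu$ be the uniform measure on a finite symmetric generating set, and let $(\gamma_i)_{i\in\Z}$ be independent with law $\mu$.
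For $n\geq1$ put
\[
w_n=\gamma_1\cdots\gamma_n,\qquad w_{-n}=\gamma_0^{-1}\gamma_{-1}^{-1}\cdots\gamma_{1-n}^{-1}.
\]
The drift $\ell=\lim_nd(o,w_no)/n$ exists and is constant almost surely.
We use two known results.
\begin{itemize}
\item If $\ell=0$, then $\Gamma$ fixes a point of $\bd X$ or preserves a flat (Izeki~\cite[Theorem~A]{Ize23}).
Thus $\ell>0$ in our situation.
\item If $\ell>0$, then almost surely there are $\xi^\pm\in\bd X$ with $d(w_{\pm n}o,c_{\xi^\pm}(\ell n))/n\to0$ (Karlsson and Margulis~\cite{KM99}).
\end{itemize}
These two results are also the starting point of~\cite{HIJKW26}.

The points $\xi^-$ and $\xi^+$ are independent and have the same law $\nu$.
Put $Y=\supp\nu$.
This compact set is $\Gamma$-invariant, because $\nu=\sum_\gamma\mu(\gamma)\gamma_*\nu$.
We call $(a,b)\in Y\times Y$ \emph{generic} if $\angle(a,b)=\pi$ and the $\Gamma$-orbit of $(a,b)$ is dense in $Y\times Y$.

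\begin{lem}\label{lem:walk}
Almost every pair with respect to $\nu\times\nu$ is generic.
Any two points of $Y$ are dual.
\end{lem}

\begin{proof}
The variable $d(w_{-n}o,w_no)$ has the same law as $d(o,w_{2n}o)$.
Hence $d(c_{\xi^-}(\ell n),c_{\xi^+}(\ell n))/(\ell n)\to2$ in probability.
By \ref{A3}, we have $\angle(\xi^-,\xi^+)=\pi$ almost surely.

Let $S$ be the shift of the sequence $(\gamma_i)$.
Then $(\xi^-,\xi^+)\circ S^n=w_n^{-1}(\xi^-,\xi^+)$.
Since $S$ is ergodic, this sequence almost surely visits every non-empty member of a countable base of $Y\times Y$.
This proves the first assertion.

Fix a metric inducing the topology of $\overline X$.
In this metric, the distance from $w_no$ to $\xi^+$ tends to zero in probability.
So does the distance from $w_n^{-1}o=(w_{-n}\circ S^n)o$ to $\xi^-\circ S^n$.
Since $S$ is mixing, the law of $(\xi^+,\xi^-\circ S^n)$ converges weakly to $\nu\times\nu$.
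The same therefore holds for $(w_no,w_n^{-1}o)$.
In particular, every neighborhood in $\overline X\times\overline X$ of a point of $Y\times Y$ contains a pair $(go,g^{-1}o)$.
\end{proof}

\begin{lem}[Intermediate points]\label{lem:between}
Suppose that $\Gamma$ has no Schottky subgroup.
Then for all $a,b\in Y$ and $\theta\in(0,\pi)$ there is $y\in Y$ such that
\begin{equation}\label{eq:between}
\angle(a,y)\leq\theta,\qquad\angle(y,b)\leq\pi-\theta.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $\theta<\pi/2$.
Exchanging $a$ and $b$ then gives $\theta>\pi/2$, and a limit gives $\theta=\pi/2$.

The set of pairs $(a,b)$ for which $y$ exists is $\Gamma$-invariant, and it is closed by \ref{A1}.
Suppose that it is not all of $Y\times Y$.
Then it contains no generic pair.

By Lemma~\ref{lem:walk}, we can choose four points $p_s\in Y$, $s\in\{\pm1,\pm2\}$, such that $(p_r,p_s)$ is generic whenever $r\neq s$.
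Put
\[
K_s=\{y\in Y\mid\angle(y,p_s)\leq\theta\},\qquad
O_s=\{y\in Y\mid\angle(y,p_s)>\pi-\theta\}.
\]
The sets $K_s$ are compact, the sets $O_s$ are open in $Y$, and $K_r\subset O_s$ for $r\neq s$.
Choose compact neighborhoods $N_r$ of $K_r$ in $Y$ such that $N_r\subset O_s$ for $r\neq s$.

By duality, there are $g_{s,n}\in\Gamma$ with $g_{-s,n}=g_{s,n}^{-1}$ and $g_{s,n}o\to p_s$.
We claim that for all large $n$ the elements $g_s=g_{s,n}$ satisfy
\begin{equation}\label{eq:pingpong}
g_sz\in N_s\quad\text{and}\quad\beta_z(g_s^{-1}o)\geq1
\qquad\text{for all }z\in N_r,\ r\neq-s.
\end{equation}
Otherwise \eqref{eq:pingpong} fails along a subsequence for fixed $r,s$ and points $z_n\to z\in N_r$.
We have $\angle(z,p_{-s})>\pi-\theta>\pi/2$.
By Lemma~\ref{lem:pi}, all accumulation points of $g_{s,n}z_n$ lie in $K_s$, and $\beta_{z_n}(g_{s,n}^{-1}o)\to+\infty$.
This contradiction proves the claim.

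Let $u=g_{s_k}\cdots g_{s_1}$ be a reduced word.
Take $z_0\in N_{s_1}$ and put $z_i=g_{s_i}z_{i-1}$.
Then $z_i\in N_{s_i}$ by induction.
From~\eqref{eq:cocycle} and~\eqref{eq:pingpong} we get
\[
d(o,uo)\geq\beta_{z_0}(u^{-1}o)=\sum_{i=1}^k\beta_{z_{i-1}}(g_{s_i}^{-1}o)\geq k.
\]
Thus $g_1$ and $g_2$ freely generate a Schottky subgroup, contrary to the assumption.
\end{proof}

A priori, the points given by Lemma~\ref{lem:between} for different $\theta$ may lie on different geodesics from $a$ to $b$.
To avoid this, we apply the lemma to pairs at distance slightly less than $\pi$.

\begin{prop}[Paths of length at most $\pi$]\label{prop:paths}
Suppose that $\dim X\leq2$ and that $\Gamma$ has no Schottky subgroup.
Then any two points of $Y$ are joined by a path in $Y$ of length at most $\pi$.
\end{prop}

\begin{proof}
First let $(a,b)$ be generic.
For small $s>0$, Lemma~\ref{lem:between} gives $y_s\in Y$ with $\angle(a,y_s)=s$ and $\angle(y_s,b)=\pi-s$.
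Let $\sigma_s\colon[0,\pi]\to\bd X$ be the geodesic from $a$ to $b$ through $y_s$.

Fix $\theta\in(0,\pi)$.
Applying the lemma to $(y_s,b)$, we find $z_s\in Y$ with
\[
\angle(y_s,z_s)\leq\theta,\qquad\angle(z_s,b)\leq\pi-\theta.
\]
The triangle $(y_s,z_s,b)$ has perimeter at most $2\pi-s$, so it is a tripod by Lemma~\ref{lem:cat1}(iii).
Write its center as $\sigma_s(t)$.
Then $t-s\leq\theta$ and $\pi-t\leq\pi-\theta$, so $|t-\theta|\leq s$.
The leg ending at $z_s$ has length at most $s/2$.
Hence
\[
\angle(\sigma_s(\theta),z_s)\leq3s/2.
\]
Let $\sigma$ be the pointwise $\omega$-limit of $\sigma_{1/k}$.
It is a $1$-Lipschitz path from $a$ to $b$.
By \ref{A1}, we have $\sigma(\theta)=\lim_\omega z_{1/k}\in Y$.
As $\theta$ was arbitrary, $\sigma$ lies in $Y$.

For any $a',b'\in Y$, choose $g_k\in\Gamma$ with $(g_ka,g_kb)\to(a',b')$.
The pointwise $\omega$-limit of $g_k\sigma$ is the required path from $a'$ to $b'$.
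\end{proof}

\section{Proofs of main theorems}
We now prove Theorems~\ref{thm:tits} and~\ref{thm:fixed}, in this order.
Throughout this section, $X$ is a proper CAT(0) space of dimension at most two.

The first step is a rigidity statement which involves no group.

\begin{prop}[From paths to a building]\label{prop:building}
Let $Y\subset\bd X$ be a non-empty closed set in which any two points are joined by a path of length at most $\pi$.
Then one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $(Y,\angle)$ is an $\R$-tree;
\item there is a closed convex set $Z\subset X$ which is a two-dimensional Euclidean building, satisfies $\bd Z=Y$, and is preserved by every isometry of $X$ preserving $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cat1}(iii), the space $(Y,\angle)$ is geodesic.
If it contains no embedded circle, it is an $\R$-tree.
So assume that it contains one.
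By Lemma~\ref{lem:cat1}(ii), this gives a Lipschitz loop in $Y$ which is essential in $(\bd X,\angle)$.

\smallskip
\emph{Step 1: short loops.}
Let $C$ be a Lipschitz loop in $Y$, and let $\varphi$ be a continuous map from $(Y,\angle)$ to some space such that $\varphi\circ C$ is essential.
We claim that for all $\xi\in Y$ and $\varepsilon>0$ there is a Lipschitz loop $T$ in $Y$ through $\xi$, of length at most $2\pi+\varepsilon$, such that $\varphi\circ T$ is essential.

Divide $C$ into paths of length at most $\varepsilon$.
Join $\xi$ to each division point by a path in $Y$ of length at most $\pi$.
This gives finitely many triangular loops based at $\xi$, each of length at most $2\pi+\varepsilon$.
Their product is freely homotopic to $C$ in $Y$.
Hence one of them has essential image under $\varphi$.

\smallskip
Now define
\[
Z=\{x\in X\mid\log_x\circ\,C\text{ is essential in }\Sigma_x\text{ for some Lipschitz loop }C\text{ in }Y\}.
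\]
Every isometry preserving $Y$ preserves $Z$.

\smallskip
\emph{Step 2: $Z$ is non-empty.}
By Step~1, there is a Lipschitz loop $T$ in $Y$ of length less than $3\pi$ which is essential in $(\bd X,\angle)$.
Divide it by points $\zeta_1,\zeta_2,\zeta_3$ into three paths of length less than $\pi$.
Each point of $T$ is at distance less than $\pi/2$ from some $\zeta_i$.
By Lemma~\ref{lem:cat1}(i), every $\eta\in\bd X$ therefore satisfies $\angle(\eta,\zeta_i)>\pi/2$ for some $i$.

By~\eqref{eq:slope}, the convex function $\beta=\max_i\beta_{\zeta_i}$ tends to $+\infty$ along every ray from $o$.
The closed convex set $\{\beta\leq0\}$ contains $o$ and no ray from $o$, so it is compact.
Thus $\beta$ attains its minimum at a point $x$.

Suppose that $\log_x\circ\,T$ is null-homotopic.
By Lemma~\ref{lem:cat1}(iv), some $v\in\Sigma_x$ satisfies $\angle_x(v,\zeta_i)<\pi/2$ for all $i$.
By density, we may assume that $v$ is the direction of a geodesic.
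All three functions $\beta_{\zeta_i}$ initially decrease along this geodesic, contradicting the choice of $x$.
Hence $x\in Z$.

\smallskip
\emph{Step 3: for all $x\in Z$ and $\xi\in Y$ there is a two-dimensional flat $F$ with $x\in F$ and $\xi\in\bd F\subset Y$.}
Step~1 provides $(1+1/k)$-Lipschitz loops $T_k\colon\R/2\pi\Z\to Y$ such that $T_k(0)=\xi$ and $\log_x\circ\,T_k$ is essential.
Their pointwise $\omega$-limit $T$ is a $1$-Lipschitz loop in $Y$ with $T(0)=\xi$.

Fix $t$.
By Lemma~\ref{lem:cat1}(i), there is $t_k$ with $\angle_x(T_k(t),T_k(t_k))=\pi$.
The Lipschitz bound forces $t_k\to t+\pi$.
Hence $\angle_x(T_k(t),T_k(t+\pi))\to\pi$, and \ref{A2} gives $\angle_x(T(t),T(t+\pi))=\pi$.
For $0\leq u\leq\pi$ it follows that
\[
u\geq\angle(T(t),T(t+u))\geq\angle_x(T(t),T(t+u))\geq\pi-(\pi-u)=u.
\]
Send the point of $\R^2$ with polar coordinates $(r,t)$ to the point at distance $r$ from $x$ on the ray to $T(t)$.
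By \ref{A3}, this map is an isometric embedding.
Its image is the required flat.

\smallskip
\emph{Step 4: conclusion.}
Let $\mathcal F$ be the family of two-dimensional flats whose boundary lies in $Y$.
If $x\in F\in\mathcal F$, then $\log_x(\bd F)$ is an embedded circle, hence is essential.
Together with Step~3, this shows that $Z$ is the union of the members of $\mathcal F$.
Since $X$ is proper and $Y$ is closed, a sequence in $\mathcal F$ meeting a bounded set subconverges to a member of $\mathcal F$.
Thus $Z$ is closed.

Let $x,x'\in Z$ be distinct, and choose $F'\in\mathcal F$ containing $x'$.
By Lemma~\ref{lem:cat1}(i), there is $\xi\in\bd F'$ with $\angle_{x'}(x,\xi)=\pi$.
Then $x'$ lies on the ray from $x$ to $\xi$.
By Step~3, this ray lies in a member of $\mathcal F$.
So any two points of $Z$ lie in a common two-dimensional flat contained in $Z$.
It follows that $Z$ is convex and, by Theorem~\ref{thm:kleiner}, that it is a Euclidean building.

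Step~3 gives $Y\subset\bd Z$.
We have just seen that every segment from $x$ in $Z$ extends to a ray ending in $Y$.
Since $Y$ is closed, $\bd Z\subset Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tits}]
First let $\Gamma$ be finitely generated, and suppose that (i), (ii) and (iii) all fail.
Let $Y$ be as in Section~\ref{sec:paths}.
By Proposition~\ref{prop:paths}, we can apply Proposition~\ref{prop:building} to it.
In case (a), $(Y,\angle)$ is a bounded complete $\R$-tree, and $\Gamma$ fixes its circumcenter.
In case (b), Lemmas~\ref{lem:walk} and~\ref{lem:type} show that the invariant building $Z$ is a flat.
Both conclusions are contradictions.

Now let $\Gamma$ be any group without a Schottky subgroup.
For each finite set $A\subset\Gamma$, the group $\langle A\rangle$ fixes a point $\xi_A\in\bd X$ or preserves a flat $F_A$.
Take an ultrafilter on the set of finite subsets of $\Gamma$ which contains $\{A\mid\gamma\in A\}$ for every $\gamma\in\Gamma$.

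If $\xi_A$ exists for almost all $A$, then its limit is fixed by $\Gamma$.
Otherwise $F_A$ exists for almost all $A$.
The projection $p_A$ of $o$ to $F_A$ satisfies $d(p_A,\gamma p_A)\leq d(o,\gamma o)$ for $\gamma\in A$.
If the limit of $p_A$ lies in $\bd X$, it is therefore fixed by $\Gamma$.
If it lies in $X$, then the flats $F_A$ converge to a $\Gamma$-invariant flat.
\end{proof}

To deduce Theorem~\ref{thm:fixed}, we have to deal with a fixed point at infinity.
For a finite set $A$ of isometries, put $\delta_A(x)=\max_{h\in A}d(x,hx)$.
The next two lemmas follow the rescaling method used in~\cite{IK24,HIJKW26}, which goes back to Gromov and Shalom.

\begin{lem}\label{lem:choice}
Let $f\colon X\to(0,+\infty)$ be continuous and let $R>0$.
There is $x\in X$ such that $f\geq f(x)/2$ on the closed ball $B(x,Rf(x))$.
\end{lem}

\begin{proof}
Otherwise there is a sequence with $d(x_k,x_{k+1})\leq Rf(x_k)$ and $f(x_{k+1})<f(x_k)/2$.
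It converges to a point where $f$ vanishes.
\end{proof}

\begin{lem}[Limit action on a tree]\label{lem:tree}
Let $\Gamma$ be generated by a finite set $A$ and fix $\xi\in\bd X$.
Suppose that there are $x_n\in X$ and $r_n>0$ with
\begin{equation}\label{eq:scales}
\delta_A(x_n)\leq2r_n,\qquad\delta_A\geq r_n/2\ \text{ on }B(x_n,nr_n).
\end{equation}
Then $\Gamma$ acts on an $\R$-tree $T$, and on $\R$ by translations, in such a way that the product action on $T\times\R$ has no global fixed point.
Moreover, each $h\in\Gamma$ which fixes a point of $B(x_n,r_n)$ for every $n$ fixes a point of $T\times\R$.
\end{lem}

\begin{proof}
Let $c_n$ be the ray from $x_n$ to $\xi$.
Since $\Gamma$ fixes $\xi$, the function $\delta_A$ is non-increasing along $c_n$.
Hence $\Gamma$ acts on the ultralimit
\[
X'=\lim_\omega\bigl(X,\ d/r_n,\ c_n(nr_n/2)\bigr).
\]
This is a complete CAT(0) space of dimension at most two, and $\delta_A\geq1/2$ on $X'$ by~\eqref{eq:scales}.

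The rays $c_n$ converge to a line $c$ on which $\delta_A\leq2$.
Thus $\Gamma$ fixes both endpoints of $c$ and preserves its parallel set.
By~\cite[II.2.14]{BH99}, this closed convex set splits as $T\times\R$.
The action respects the splitting and is by translations on $\R$.
The CAT(0) space $T$ has dimension at most one, so it is an $\R$-tree.

If $h$ fixes a point of $B(x_n,r_n)$, it fixes the ray from that point to $\xi$.
This ray stays within $r_n$ of $c_n$.
Hence $h$ fixes a point of $X'$, and also its projection to $T\times\R$.
\end{proof}

The last ingredient rules out rotations by small angles, provided that we move far enough towards the fixed point at infinity.

\begin{lem}[Displacement of an elliptic isometry]\label{lem:displacement}
Let $h$ be an isometry of $X$ which fixes $\xi\in\bd X$ and has non-empty fixed set $\Fix h\subset X$.
Let $x\in X$, and let $y$ be a point of the ray from $x$ to $\xi$ with $d(x,y)\geq2d(x,\Fix h)$.
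Then
\[
d(x,hx)\geq d(y,hy)\geq\sqrt3\,d(y,\Fix h).
\]
\end{lem}

\begin{proof}
The first inequality holds because $h$ fixes $\xi$.
For the second, we may assume that $\rho=d(y,\Fix h)>0$.
Let $p$ be the projection of $y$ to $\Fix h$, and put $v=\log_py$ and $e=\log_p\xi$.

The distance to $\Fix h$ is convex along the ray.
Its right derivative at $y$ is thus at least $-d(x,\Fix h)/d(x,y)\geq-1/2$.
This derivative is at most that of the distance to $p$, which is $-\cos\angle_y(p,\xi)$.
Hence $\angle_y(p,\xi)\geq\pi/3$, and \ref{A4} gives $\angle_p(v,e)\leq2\pi/3$.

We claim that every $m\in\Sigma_p$ fixed by $h$ satisfies $\angle_p(m,v)\geq\pi/2$.
Suppose not, and let $K$ be the closure of $\{h^ky\mid k\in\Z\}$.
It is a compact subset of the sphere of radius $\rho$ about $p$, and $\angle_p(m,z)=\angle_p(m,v)<\pi/2$ for all $z\in K$.
Choose a geodesic $c$ from $p$ whose direction makes an angle less than $\pi/2$ with all points of $K$.
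For each $z\in K$ we have $d(c(t),z)<\rho$ for some $t>0$, and then for all smaller $t>0$ by convexity.
By compactness, one $t$ works for all $z\in K$.
The circumcenter of $K$ is therefore a fixed point of $h$ at distance less than $\rho$ from $y$.
This contradiction proves the claim.

The geodesics $[e,v]$ and $h[e,v]=[e,hv]$ intersect in a segment $[e,m]$, and $h$ fixes $m$.
By the claim, the arc $[v,m]\cup[m,hv]$ has length between $\pi$ and $4\pi/3$.
If $\angle_p(v,hv)<2\pi/3$, then Lemma~\ref{lem:cat1}(iii) shows that this arc equals $[v,hv]$, which is too short.
Thus $\angle_p(y,hy)\geq2\pi/3$, and the law of cosines gives $d(y,hy)\geq\sqrt3\,\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Every element has bounded orbits, so there is no Schottky subgroup.
By Theorem~\ref{thm:tits}, two cases remain.

\smallskip
\emph{(A) The group preserves a flat $F$.}
Let $\Gamma_0$ be the orientation-preserving part of the image of $\Gamma$ in the isometry group of $F$.
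By projection, every element has a fixed point in $F$.
Thus $\Gamma_0$ contains no non-trivial translation.
If $\Gamma_0$ is trivial, the image of $\Gamma$ is finite and has a fixed point.
Otherwise $F$ is a plane, and $\Gamma_0$ is abelian because its commutators are translations.
So it consists of rotations with a unique common center, which is fixed by $\Gamma$.

\smallskip
\emph{(B) The group fixes $\xi\in\bd X$.}
Suppose that $\Gamma$ has no fixed point in $X$.
Let $A$ consist of a finite symmetric generating set and all products of two of its elements.
The function
\[
f(x)=\max_{h\in A}d(x,\Fix h)
\]
is positive and $1$-Lipschitz, and $\delta_A\leq2f$.
By Lemma~\ref{lem:choice}, there are $x_n$ such that $f\geq r_n/2$ on $B(x_n,5nr_n)$, where $r_n=f(x_n)$.

Let $x\in B(x_n,nr_n)$, and let $y$ be the point at distance $2f(x)$ from $x$ on the ray to $\xi$.
Since $f(x)\leq(n+1)r_n$, we have $d(y,x_n)\leq(3n+2)r_n\leq5nr_n$.
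Applying Lemma~\ref{lem:displacement} to each $h\in A$, we get
\[
\delta_A(x)\geq\sqrt3\,f(y)\geq r_n/2.
\]
Thus~\eqref{eq:scales} holds.

By Lemma~\ref{lem:tree}, $\Gamma$ acts on $T\times\R$ without a global fixed point, while each element of $A$ has a fixed point.
In particular, the action on $\R$ is trivial.
On the $\R$-tree $T$, the generators and their pairwise products have fixed points.
By Serre's lemma~\cite[I.6.5]{Ser80}, which holds equally for $\R$-trees (see~\cite{CM87}), $\Gamma$ fixes a point of $T$.
This is a contradiction.

\smallskip
Finally, an isometry of finite order fixes the circumcenter of any of its orbits.
This gives the assertion on torsion groups.
\end{proof}

\section{Groups without free subgroups and spaces of Tits diameter \texorpdfstring{$\pi$}{pi}}
We keep the assumption that $X$ is a proper CAT(0) space of dimension at most two.
In this section we prove Corollary~\ref{cor:nofree} and record a geometric consequence of Proposition~\ref{prop:building}.

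\begin{proof}[Proof of Corollary~\ref{cor:nofree}]
Assume that $\Gamma$ has no non-abelian free subgroup.
Then (i) or (ii) of Theorem~\ref{thm:tits} holds.

Suppose that $\Gamma$ preserves a flat.
Its image in the isometry group of the flat is finitely generated and solvable, and it is infinite because there is no fixed point.
The last term of finite index in the derived series of this image is finitely generated and has infinite abelianization.
Hence it maps onto $\Z$.

Suppose that $\Gamma$ fixes a point of $\bd X$, and let $A$ be a finite generating set.
Lemma~\ref{lem:choice}, applied to $f=\delta_A$, gives~\eqref{eq:scales} with $r_n=\delta_A(x_n)$.
Consider the action on $T\times\R$ from Lemma~\ref{lem:tree}.
If the action on $\R$ is non-trivial, then $\Gamma$ maps onto $\Z$.
Otherwise $\Gamma$ has no fixed point in $T$, and by Serre's lemma some element acts hyperbolically on $T$.
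Since there is no non-abelian free subgroup, $\Gamma$ fixes an end of $T$ or preserves a line~\cite[Theorem~2.7]{CM87}.
A subgroup of index at most two then fixes an end.
Its Busemann character is a non-zero homomorphism to $\R$, so this subgroup maps onto $\Z$.
\end{proof}

\subsection{Application: spaces of Tits diameter \texorpdfstring{$\pi$}{pi}}
The diameter rigidity conjecture of Ballmann and Buyalo~\cite{BB08} concerns geodesically complete proper CAT(0) spaces with a geometric group action whose Tits boundary has diameter $\pi$.
It predicts that they are symmetric spaces, Euclidean buildings or products.
See~\cite{BB95} for two-dimensional complexes, and~\cite{Ric19,Sta24} for related rigidity theorems in the presence of a group action.
In dimension two, Proposition~\ref{prop:building} gives the conclusion without any group.

\begin{cor}
Suppose that $X$ is geodesically complete and is not a point, and that its Tits boundary has diameter at most $\pi$.
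Then $X$ is a two-dimensional Euclidean building.
\end{cor}

\begin{proof}
Finite Tits distances in the boundary of a proper space are realized by paths~\cite[II.9.20]{BH99}.
So Proposition~\ref{prop:building} applies to $Y=\bd X$.
In case (a), the center of the tree would be within $\pi/2$ of every point.
This is impossible, because every ray extends to a line.
Hence there is a convex building $Z$ with $\bd Z=\bd X$.

If some $x$ lay outside $Z$, we could extend the segment from its projection on $Z$ through $x$ to a ray.
The distance to $Z$ would grow linearly along this ray, so its endpoint would not belong to $\bd Z$.
Thus $X=Z$.
\end{proof}

\end{document}
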